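\documentclass[reqno]{amsart}
\usepackage{amssymb}
\newcommand{\R}{\mathbb R}
\newcommand{\ve}{\varepsilon}
\newcommand{\vs}{\varsigma}
\newcommand{\HH}{\mathcal H}
\newcommand{\MM}{\mathcal M}
\newcommand{\LL}{\mathcal L}
\newcommand{\TT}{\mathcal T}
\newcommand{\RR}{\mathcal R}
\newcommand{\CC}{\mathcal C}
\newcommand{\jx}{\langle x\rangle}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\sech}{sech}
\newtheorem{teo}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\numberwithin{equation}{section}

\begin{document}

\title[Nonlocal minimal surfaces with several ends]{Embedded nonlocal minimal surfaces with prescribed genus and number of ends}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The fractional catenoid of D\'avila, del Pino and Wei is an $s$-minimal surface in $\R^3$ of genus zero with two conical ends. For $s$ close to $1$ we construct connected, properly embedded $s$-minimal surfaces with $k$ conical ends, for every $k\ge3$. If $k=3$ or $k=4$, every genus $g\ge0$ occurs. Thus the nonlocal analogues of the L\'opez--Ros theorem and of the Hoffman--Meeks conjecture are false. If $k\ge5$, every genus outside a set of density zero occurs, and the remaining ones occur under an explicit spectral condition. We also prove that the balancing system for the slopes of the ends has a unique solution, which is nondegenerate.
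\end{abstract}

\maketitle

\section{Introduction}

\subsection{Fractional minimal surfaces}
Let $0<s<1$ and let $E\subset\R^3$ be an open set with $C^2$ boundary $\Sigma$. We call $\Sigma$ \emph{$s$-minimal} if
\[
H^s_\Sigma(p):=\mathrm{p.v.}\int_{\R^3}\frac{\chi_E(y)-\chi_{E^c}(y)}{|y-p|^{3+s}}\,dy=0\qquad\text{for all }p\in\Sigma .
\]
This is the Euler--Lagrange equation of the fractional perimeter of Caffarelli, Roquejoffre and Savin \cite{CRS}. If $\Sigma$ has quadratic area growth and the unit normal $\nu$ points into $E$, the divergence theorem gives
\begin{equation}\label{bdry}
H^s_\Sigma(p)=\frac2s\int_\Sigma\frac{(y-p)\cdot\nu(y)}{|y-p|^{3+s}}\,d\sigma(y).
\end{equation}

Few entire solutions are known in $\R^3$. For $s$ close to $1$, D\'avila, del Pino and Wei \cite{DPW} constructed the fractional catenoid and a surface with two sheets. Helicoids are $s$-minimal \cite{CDP}, and so are suitable unions of concentric spheres \cite{GNT}. Stable solutions with many components in a ball are constructed in \cite{DDSV}. Restrictions on the behavior at infinity are proved in \cite{CV,CT}. In higher dimensions there has been much recent progress on the Lawson cones of \cite{DPW}, see \cite{Pal,PW,GQWZ}.

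For classical minimal surfaces, the genus $g$ restricts the number $k$ of ends. By the theorems of L\'opez--Ros \cite{LR} and Collin \cite{Col}, the catenoid is the only connected, properly embedded minimal surface with $g=0$ and $2\le k<\infty$. The Costa--Hoffman--Meeks surfaces \cite{HM} have $k=3$ and any $g\ge1$. Hoffman and Meeks conjectured that $k\le g+2$ always holds, see \cite{MeP}.

\subsection{Surfaces with several ends}
Throughout, $\ve=1-s$, and points of $\R^3$ are written $(x,x_3)$ with $x\in\R^2$.

\begin{teo}\label{teo1}
For every $k\ge5$ there is an integer $m_k$ such that the following holds. Suppose that either
\begin{itemize}
\item[(i)] $k\in\{3,4\}$ and $g\ge0$ is arbitrary, or
\item[(ii)] $k\ge5$ and $g+k-2=mR$ for some integers $m\ge m_k$ and $R\ge k-2$.
\end{itemize}
Then for all $s$ sufficiently close to $1$ there is a connected, properly embedded $s$-minimal surface in $\R^3$ of genus $g$ with $k$ ends. Outside a compact set it consists of $k$ graphs
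\begin{equation}\label{ends}
x_3=\sqrt\ve\,\big(a^\ve_j|x|+O(|x|^\gamma)\big),\qquad a_1^\ve>\dots>a_k^\ve,\quad\gamma<1 .
\end{equation}
\end{teo}

The types $(g,k)=(0,3)$ and $(0,4)$ have no classical counterpart. These two and $(1,4)$ violate the Hoffman--Meeks bound.

Condition (ii) excludes only $O(N/\log N)$ of the genera $g\le N$. Indeed, let $M=\max(m_k,k)$, and suppose that $n$ is not a product of two integers $\ge M$. If $n$ has a prime factor $p\ge M$, then $n/p<M$. Otherwise $n<M^3$, because either $n<M$ or $n$ has a divisor in $[M,M^2)$.

\subsection{The system for the sheets}
Our surfaces consist of $k$ sheets $x_3\approx\sqrt\ve f_j(x)$ joined by small catenoidal necks. On $\Omega=\{a\in\R^k:a_1>\dots>a_k\}$ let
\[
U(a)=2\sum_{i<j}(-1)^{i+j}\log(a_i-a_j).
\]
The sheets are governed by the system
\begin{equation}\label{toda}
\Delta f+\nabla U(f)=0,\qquad f:\R^2\to\Omega .
\end{equation}
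It was derived formally in \cite{DPW}, and it also appears in the regularity theory of stable solutions \cite{CDSV,DSTV}. The cone $f=a|x|$ solves it when $a+\nabla U(a)=0$. In \cite{DPW} a solution $a$ is found, and surfaces with $k$ sheets are announced provided that $a$ is nondegenerate. This hypothesis always holds.

\begin{teo}\label{teo2}
For every $k\ge2$ the function $U$ is convex. The equation $a+\nabla U(a)=0$ has exactly one solution in $\Omega$, and it is nondegenerate. For every $b\in\Omega$ and $s$ close to $1$ there is an $s$-minimal surface of revolution made of $k$ entire graphs, which satisfy \eqref{ends} and meet the axis at heights $\sqrt\ve(b_j+o(1))$.
\end{teo}

From now on $a$ denotes this solution, and $A=D^2U(a)\ge0$. In all our results $a^\ve\to a$ as $s\to1$. Let $f_0$ be the radial solution of $\Delta f_0=1/f_0$ with $f_0(0)=1$, and put $q(t)=e^{2t}/f_0(e^t)^2$. For an integer $m\ge1$ consider the following condition.
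\begin{itemize}
\item[$(N_{k,m})$] If $\lambda$ is an eigenvalue of $A$ and $n$ is a multiple of $m$ with $n^2\ge\lambda+1$, then $w''+(\lambda q-n^2)w=0$ has no nonzero solution in $H^1(\R)$.
\end{itemize}
We shall see that $q<4/3$, so only the finitely many pairs with $\lambda+1\le n^2<4\lambda/3$ matter.

\begin{teo}\label{teo3}
Let $k\ge3$, assume $(N_{k,m})$, and let $n_2,\dots,n_{k-1}$ be positive multiples of $m$. Then the conclusion of Theorem \ref{teo1} holds with $g=\sum_{i=2}^{k-1}(n_i-1)$. In particular, $(N_{k,1})$ implies that every genus occurs with $k$ ends.
\end{teo}

We prove $(N_{k,1})$ for $k=3,4$, and $(N_{k,m})$ for all $k$ and large $m$. We have not proved $(N_{k,1})$ for $k\ge5$, so the genera missing from Theorem \ref{teo1}, genus zero among them, remain conditional. The method is perturbative, and the range of $s$ depends on $(g,k)$.

The matching of a catenoid with a radial solution of \eqref{toda} is taken from \cite{DPW}. Joining sheets by necks subject to a balancing condition is a classical idea, see Traizet \cite{Tr} and Kapouleas \cite{Ka}, and our linear analysis on a neck is of the kind used in \cite{MaP}. The difference from the classical case is that the main force on a neck is the gradient of the gap $f_i-f_{i+1}$. The interaction between necks is smaller by a factor $|\log\ve|$. A single neck can therefore rest at a critical point of each gap, which makes genus zero possible.

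Section \ref{s2} reduces the theorems to a few propositions. Section \ref{s3} studies \eqref{toda}, Section \ref{s4} expands the nonlocal operator, Section \ref{s5} contains the linear theory, and Section \ref{s6} computes the forces.

\section{Scheme of the proof}\label{s2}

We set
\[
\delta=\sqrt\ve,\quad L=|\log\delta|,\quad\tau=\delta/L,\quad r_*=\delta^{2/3},\quad\alpha=\tfrac14,\quad\vs_j=(-1)^{j+1},
\]
and $\jx=(1+|x|^2)^{1/2}$. The constants $c$, $C$ and those implied by $O(\cdot)$ do not depend on $\delta$. \emph{The notation $X\lesssim Y$ means $|X|\le CL^CY$.} We fix a smooth nonincreasing function $\chi$ with $\chi=1$ on $(-\infty,1]$ and $\chi=0$ on $[2,\infty)$. We also fix $\gamma\in(\frac12,1)$ such that
\begin{equation}\label{gamma}
\operatorname{Re}\sqrt{n^2-\lambda}\notin[\gamma,1)\qquad\text{for all }n\in\mathbb Z\text{ and all eigenvalues }\lambda\text{ of }A .
\end{equation}
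For Theorem \ref{teo3}, $\Gamma$ is the group generated by the rotation of $\R^2$ by $2\pi/m$ and the reflection $x_2\mapsto-x_2$. For Theorem \ref{teo2}, $\Gamma=O(2)$ and there are no necks. All functions are $\Gamma$-invariant.

\subsection{The sheets}
For $R_0\ge1$ let
\begin{gather*}
\|\varphi\|_Z=\|\varphi\|_{L^4(B_{2R_0})}+\sup_{|x|\ge2R_0}|x|^{2-\gamma}|\varphi|,\\
\|v\|_{C^1_\gamma}=\sup\,\jx^{-\gamma}\big(|v|+\jx|\nabla v|\big).
\end{gather*}

\begin{prop}\label{p1}
For each $b\in\Omega$ the radial solution $f$ of \eqref{toda} with $f(0)=b$ is entire, and $\nabla^n(f-a|x|)=O(|x|^{\gamma-n})$ at infinity for all $n$. Let $d_i=f_i-f_{i+1}$ and $T=\Delta+D^2U(f)$.
\begin{itemize}
\item[(a)] If $\Gamma=O(2)$, then $T$ has a bounded right inverse $T^{-1}:Z\to C^1_\gamma$.
\item[(b)] Under $(N_{k,m})$ we can choose $b$ such that the same holds for the dihedral group $\Gamma$, and such that there are radii $0=r_1<r_2<\dots<r_{k-1}$ with
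\begin{equation}\label{crit}
(r-r_i)\,d_i'(r)>0\qquad\text{for }r\ne r_i\text{ close to }r_i .
\end{equation}
\end{itemize}
\end{prop}

Fix such an $f$, and fix $R_0$, with $R_0>r_{k-1}+2$ in case (b). The necks between sheets $i$ and $i+1$ will lie over a finite $\Gamma$-invariant set $P_i\subset B_{R_0-1}$ of given cardinality. We assume that the points of $P=P_1\sqcup\dots\sqcup P_{k-1}$ are at mutual distance at least $5\ell$, where $\ell\in(0,\frac14)$ is fixed. Constants may depend on $\ell$ unless we say otherwise. With $\mathbf e_j$ the standard basis of $\R^k$ and $p\in P_i$, put
\[
e_p=\mathbf e_i-\mathbf e_{i+1},\quad\Lambda_p=\chi(|x|/R_0)\log|x-p|,\quad\vartheta=\prod_{p\in P}\big(1-\chi(|x-p|/r_*)\big).
\]

\begin{prop}\label{p2}
For small $\delta$ there are a smooth $u:\R^2\to\R^k$ and numbers $\sigma_p>0$, depending continuously on $P$, such that the functions
\[
F=u+\sum_{p\in P}\sigma_p\Lambda_pe_p,\qquad u^p=F-\sigma_pe_p\log|x-p|
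\]
satisfy
\begin{gather}
\Delta F+\vartheta\nabla U(F)=0\quad\text{in }\R^2\setminus P,\label{eqF}\\
2\sigma_p\log\frac2{\delta\sigma_p}=e_p\cdot u^p(p).\label{match}
\end{gather}
With $C_0$ independent of $\ell$, we have
\begin{equation}\label{estu}
\|u-f\|_{C^1_\gamma}\le C_0/L,\qquad2L\sigma_p=d_i(|p|)+o(1)\quad(p\in P_i).
\end{equation}
Moreover $F_j-F_{j+1}\ge d_j/4$ where $\dist(x,P)\ge r_*/2$. For all $n\ge0$, we have $\nabla^{2+n}u\lesssim(\dist(x,P)+r_*)^{-n}$ on bounded sets and $\nabla^n(u-a|x|)=O(|x|^{\gamma-n})$ at infinity.
\end{prop}

\subsection{The approximate surface}
Lemma \ref{cone} below gives $a^\ve\in\Omega$ with $a^\ve-a\lesssim\delta$ such that the union of the cones $x_3=\delta a_j^\ve|x|$ is $s$-minimal away from the origin. We start from the $k$ graphs
\begin{equation}\label{sheets}
x_3=\delta F_j(x)+\delta(a_j^\ve-a_j)|x|\big(1-\chi(|x|/R_0)\big).
\end{equation}
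For $p\in P_i$ write $r=|x-p|$, $\tau_p=\delta\sigma_p$ and $z_p=\frac\delta2(u_i^p+u^p_{i+1})(p)$. Note that $\tau_p$ is comparable to $\tau$. Let $\zeta=1-\chi$. Over $r\le\ell$ we replace sheets $i$ and $i+1$ by the neck
\begin{equation}\label{neck}
\begin{aligned}
x&=p+\tau_p\cosh t\,(\cos\theta,\sin\theta),\\
x_3&=z_p+\tau_pt+\delta\zeta(t)\big(u^p_i(x)-u_i^p(p)\big)+\delta\zeta(-t)\big(u^p_{i+1}(x)-u_{i+1}^p(p)\big).
\end{aligned}
\end{equation}
We regard its parts $t\ge2$ and $t\le-2$ as belonging to sheets $i$ and $i+1$. By \eqref{match} they differ from \eqref{sheets} by $O(\tau^3/r^2)$, and we interpolate on $\ell\le r\le2\ell$. This defines a surface $\Sigma_0$ with inclusion $X$. We orient it so that $\vs_j\nu_3>0$ on sheet $j$.

Let $N=(0,0,\vs_j)$ on sheet $j$. On $|t|\le2$ we interpolate, using $\chi(|t|)$, between this field and the unit normal $\nu_c$ of the exact catenoid. For a function $h$ on $\Sigma_0$, let $\Sigma_h$ be parametrized by $X_h=X+hN$. We denote the heights of its sheets by $G=(G_1,\dots,G_k)$.

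Let $\rho(x)$ be a smooth function equal to $(r^2+\tau_p^2)^{1/2}$ for $r\le\ell$, equal to $|x|$ for $|x|\ge2R_0$, and comparable to $1$, with bounded derivatives, elsewhere. Let $\mathfrak g$ be the metric on $\Sigma_0$ which equals the metric of the exact catenoid on \eqref{neck} and $|dx|^2$ on \eqref{sheets}, interpolated as before. Then $\rho^{-2}\mathfrak g$ has uniformly bounded geometry. Using its unit balls $B(\xi)$ and its H\"older norms, we define $\CC^\beta$ by
\[
\|h\|_\beta=\sup_{\xi=(x,x_3)\in\Sigma_0}\jx^{-\gamma}\|h\|_{C^\beta(B(\xi))}.
\]
By \eqref{bdry}, we look for a zero of
\begin{equation}\label{defH}
\HH(h)(\xi)=-\frac{2\ve}\pi\rho(\xi)^{2-\ve}\int_{\Sigma_h}\frac{(y-X_h(\xi))\cdot\nu(y)}{|y-X_h(\xi)|^{3+s}}\,d\sigma(y).
\end{equation}

\begin{prop}\label{p3}
There is $c_0>0$ such that $\Sigma_h$ is properly embedded for real $h$ with $\|h\|_{2+\alpha}<c_0\tau$. The map $\HH$ extends holomorphically to the corresponding complex ball, with values in $\CC^{\alpha+\ve}$, and
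\[
\|\HH(h)\|_{\alpha+\ve}\lesssim\delta,\qquad\|\HH(0)\|_{\alpha+\ve}\lesssim\delta^2 .
\]
\end{prop}

Let $Z_p=\chi(|t|)(\cos\theta,\sin\theta)$ on the neck at $p$, and $Z_p=0$ elsewhere.

\begin{prop}\label{p4}
There is a real linear map $\varphi\mapsto(h,(c_p)_{p\in P})$, with $c_p\in\R^2$, depending continuously on $P$, such that
\[
\HH'(0)h=\varphi+\sum_pc_p\cdot Z_p,\qquad\|h\|_{2+\alpha}+\sum_p|c_p|\lesssim\delta^{-1/8}\|\varphi\|_{\alpha+\ve}.
\]
\end{prop}

By Cauchy's estimates, $\HH(h)-\HH(0)-\HH'(0)h$ has Lipschitz constant $\lesssim\delta\tau^{-2}\delta^{7/4}\lesssim\delta^{3/4}$ on the ball $\|h\|_{2+\alpha}\le\delta^{7/4}$. The contraction principle therefore gives $h$ and $c_p$, continuous in $P$, with
\begin{equation}\label{proj}
\HH(h)=\sum_pc_p\cdot Z_p,\qquad\|h\|_{2+\alpha}\le\delta^{7/4}.
\end{equation}

\begin{prop}\label{p5}
There are vectors $\Phi_p\in\R^2$, continuous in $P$ and $\Gamma$-equivariant in $p$, such that $\Phi_p=0$ implies $c_p=0$, and
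\[
\Phi_p=\nabla(e_p\cdot u^p)(p)+O(\delta^{1/5}).
\]
\end{prop}

\subsection{Proofs of the theorems}

\begin{proof}[Proof of Theorem \ref{teo3}]
For $i\ge2$ write $n_i=m(2l_i+o_i)$ with $o_i\in\{0,1\}$. Let $P_i$ be the union of the $\Gamma$-orbits of the points with polar coordinates $(r_{ij},\theta_{ij})$, $1\le j\le l_i$, and, if $o_i=1$, of the point $(r_{i0},0)$. Here $|r_{ij}-r_i|\le w$ for a small $w>0$, and $\theta_i=(\theta_{ij})_j$ lies in the simplex $0<\theta_{i1}<\dots<\theta_{il_i}<\pi/m$. Thus $P_i$ has $n_i$ points. Let $P_1=\{0\}$ if $m\ge2$, and $P_1=\{(r_{10},0)\}$ with $|r_{10}|\le w$ if $m=1$.

Points of different sets $P_i$ stay a fixed distance apart. By Proposition \ref{p5} and \eqref{estu}, for $p\in P_i$ and small $\delta$,
\begin{equation}\label{force}
\Big|\Phi_p-\nabla d_i(p)-\frac1L\sum_{p'\in P_i\setminus\{p\}}d_i(|p'|)\frac{p-p'}{|p-p'|^2}\Big|\le\frac{C_1}L,
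\end{equation}
where $C_1$ does not depend on $\ell$.

If $l_i\ge1$, consider
\[
W_i(\theta_i)=\frac1{2m}\sum_{\{p,p'\}\subset P_i}\log\Big|\frac p{|p|}-\frac{p'}{|p'|}\Big| .
\]
This function is concave, since $\log\sin$ is, and it tends to $-\infty$ at the boundary of the simplex. Fix a point $\theta_i^*$ of the simplex, and restrict $\theta_i$ to the compact convex set $K_i=\{W_i\ge-M\}$, with $M$ large. By concavity,
\[
\nabla W_i(\theta_i)\cdot(\theta_i-\theta_i^*)\le-M-W_i(\theta_i^*)\qquad\text{on }\partial K_i .
\]
The choice of $M$ determines an admissible $\ell$.

Let $\Phi^r_{ij}$ and $\Phi^\theta_{ij}$ be the polar components of $\Phi_p$ at the point with index $ij$. For $m=1$, let $\Phi^r_{10}$ be the $x_1$-component at the point of $P_1$. If $w$ is small depending on $M$, then \eqref{force} gives
\[
\big|L\Phi^\theta_{ij}-r_i^{-1}d_i(r_i)\,\partial_jW_i\big|\le C_1+1 .
\]
We fix $M$ large, then $w$ small, and then take $\delta$ small. This gives $\Phi_i^\theta\cdot(\theta_i-\theta_i^*)<0$ for $\theta_i\in\partial K_i$. By \eqref{crit} we also have $(r_{ij}-r_i)\Phi^r_{ij}>0$ for $|r_{ij}-r_i|=w$. Hence the linear homotopy from $(\Phi^r,-\Phi^\theta)$ to $(r_{ij}-r_i,\theta_i-\theta_i^*)$ has no zero on the boundary of the parameter set. By degree theory, $(\Phi^r,\Phi^\theta)$ vanishes somewhere.

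At such a point the remaining components of the $\Phi_p$ vanish by symmetry. So all $c_p=0$, and $\Sigma_h$ is $s$-minimal. It consists of $k$ planes joined by $1+\sum_{i\ge2}n_i$ necks, with at least one neck between any two consecutive planes. It is therefore connected, with $k$ ends and genus $\sum_{i\ge2}(n_i-1)$. The expansion \eqref{ends} follows from \eqref{sheets} and \eqref{proj}.
\end{proof}

\begin{proof}[Proof of Theorems \ref{teo1} and \ref{teo2}]
Lemma \ref{spec} gives $(N_{3,1})$, $(N_{4,1})$, and $(N_{k,m})$ for $m\ge m_k$. In case (i) apply Theorem \ref{teo3} with $m=1$, $n_2=g+1$, and $n_3=1$ if $k=4$. In case (ii) choose positive multiples $n_i$ of $m$ with sum $mR$.

The first part of Theorem \ref{teo2} is Lemma \ref{convex}. The second part is \eqref{proj} with $\Gamma=O(2)$ and $P=\emptyset$.
\end{proof}

\section{The limit system}\label{s3}

\begin{lemma}\label{convex}
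The function $U$ is convex, and $\mathcal E(b)=\frac12|b|^2+U(b)$ has compact sublevel sets in $\Omega$. Hence $\mathcal E$ has a unique critical point $a$, at which $D^2\mathcal E\ge I$. Moreover $\sum a_j=0$.
\end{lemma}

\begin{proof}
We first claim that for every set $B$ of consecutive integers and every $S\subset B$,
\begin{equation}\label{block}
\sum_{i\in S,\ j\in B\setminus S,\ i<j}(-1)^{i+j+1}\ge0 .
\end{equation}
We may take $B=\{1,\dots,n\}$. Let $y=\sum_{j\in B\setminus S}\vs_j$. We show by induction on $n$ that the sum equals $y(y-1)/2$. Appending an index that belongs to $S$ changes nothing. Before an odd index is appended, $\sum_S\vs_i=-y$. If this index is not in $S$, the sum increases by $y$, and $y$ becomes $y+1$. Before an even index is appended, $\sum_S\vs_i=1-y$. If this index is not in $S$, the sum increases by $1-y$, and $y$ becomes $y-1$. This proves the formula, and \eqref{block} follows because $y$ is an integer.

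Let $b\in\Omega$ and $v\in\R^k$. Let $\phi(d)=\int_0^\infty(z-d)_+\,d\mu(z)$, where $\mu$ is a nonnegative measure. For $i<j$, the set of $x\in\R$ with $b_i,b_j\in(x,x+z)$ has length $(z-(b_i-b_j))_+$. Apply \eqref{block} to $B=\{i:b_i\in(x,x+z)\}$ and $S=\{i\in B:v_i>c\}$, and integrate with respect to $dc\,dx\,d\mu(z)$. We get
\[
\sum_{i<j}(-1)^{i+j+1}(v_i-v_j)_+\,\phi(b_i-b_j)\ge0 .
\]
Take $\phi(d)=1/d$, which corresponds to $d\mu=2z^{-3}dz$, and replace $v$ by $\pm v-cb$. With $\beta_{ij}=(v_i-v_j)/(b_i-b_j)$, this gives $\sum_{i<j}(-1)^{i+j+1}(\pm\beta_{ij}-c)_+\ge0$. Adding the two inequalities and integrating over $c>0$, we find
\[
D^2U(b)[v,v]=2\sum_{i<j}(-1)^{i+j+1}\beta_{ij}^2\ge0 .
\]

Next, the sum of $(-1)^{i+j+1}$ over all pairs $i<j$ in $B$ is $\lfloor|B|/2\rfloor$. This is nonnegative, and it is at least $1$ if $B$ contains $l$ and $l+1$. The same integration gives $\sum_{i<j}(-1)^{i+j+1}\phi(b_i-b_j)\ge\phi(b_l-b_{l+1})$. We use the convex function $\phi(d)=\log_+(D/d)$ with $D=2+2|b|$, and obtain
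\[
U(b)\ge-2\log(b_l-b_{l+1})-k\log D\qquad\text{for every }l .
\]
So the sublevel sets of $\mathcal E$ are compact. Finally, $\sum a_j=0$ because $\sum\partial_jU=0$.
\end{proof}

\begin{lemma}\label{spec}
We have $q<4/3$. The conditions $(N_{3,1})$ and $(N_{4,1})$ hold, and $(N_{k,m})$ holds whenever $m^2\ge\frac43\|A\|$.
\end{lemma}

\begin{proof}
Let $y=r/f_0$ and $p=df_0/dr>0$, so that $q=y^2$. In the variable $t=\log r$,
\[
y'=y(1-yp),\qquad p'=y-p .
\]
For $B(p)=2p-\frac89p^3$ we have the identity
\[
B(1-pB)-\frac{dB}{dp}\,(B-p)=-p^3\big(\tfrac23-\tfrac89p^2\big)^2\le0 .
\]
Hence $Y=y-B(p)$ satisfies $Y'\le c(t)Y$ for a continuous function $c$. From $f_0=1+r^2/4-r^4/64+O(r^6)$ we get $Y=-r^3/72+O(r^5)<0$ for small $r$. Therefore
\begin{equation}\label{barrier}
y<2p-\tfrac89p^3\le2/\sqrt3\qquad\text{for all }r>0 .
\end{equation}
So $q<4/3$. Testing the equation in $(N_{k,m})$ with $w$ now excludes all pairs with $n^2\ge4\lambda/3$. This proves the last assertion.

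The matrix $A$ annihilates $(1,\dots,1)$, and $Aa=a$ by homogeneity. Its trace is $4\sum_{i<j}(-1)^{i+j+1}(a_i-a_j)^{-2}$. For $k=3$ we have $a=(1,0,-1)$, so the eigenvalues are $0,1,6$.

For $k=4$ one checks that $a=(a_1,a_2,-a_2,-a_1)$, where $a_1^2+a_2^2=2$ and $a_1a_2=\sqrt2-1$. By symmetry $(1,-1,-1,1)$ is an eigenvector, with eigenvalue $4[(a_1-a_2)^{-2}-(a_1+a_2)^{-2}]=2$. The trace is $10+4\sqrt2$. So the eigenvalues are $0,1,2$ and $7+4\sqrt2$.

For $\lambda\in\{0,1,2,6\}$, the inequality $n^2\ge\lambda+1$ implies $n^2\ge4\lambda/3$. It remains to treat $\lambda=7+4\sqrt2$ and $n^2\ge16$. Let $\eta=4(1-yp)$, which is bounded by \eqref{barrier}. Using \eqref{barrier} again,
\begin{align*}
\eta'+\eta^2+\lambda q-16&=y\big[(\lambda-4+20p^2)y-32p\big]\\
&<yp\big[\tfrac2{45}(\lambda-4+20p^2)(45-20p^2)-32\big]\\
&\le yp\big[\tfrac1{90}(\lambda+41)^2-32\big]<0,
\end{align*}
because $(48+4\sqrt2)^2=2336+384\sqrt2<2880$. For $w\in H^1(\R)$ we have
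\[
0\le\int(w'-\eta w)^2=\int w'^2+(\eta'+\eta^2)w^2 .
\]
Thus $\int w'^2+(16-\lambda q)w^2>0$ unless $w=0$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p1}]
\emph{Radial solutions.} Near $r=0$ the solution exists and is analytic in $(r^2,b)$. In the variable $t=\log r$, the function $\psi=f/r$ solves
\[
\psi''+2\psi'+\nabla\mathcal E(\psi)=0 .
\]
The energy $\frac12|\psi'|^2+\mathcal E(\psi)$ has derivative $-2|\psi'|^2$. By Lemma \ref{convex} and LaSalle's principle, $\psi$ is global and $(\psi,\psi')\to(a,0)$. The characteristic exponents at this point are $-1\pm i\sqrt\lambda$, where $\lambda\ge0$ runs over the eigenvalues of $A$. This gives the asymptotics. Since the equilibrium is a sink, the same bounds hold uniformly for complex $b$ near any point of $\Omega$. Thus $T=T_b$ is a real analytic family of operators $C^{2,\alpha}_\gamma\to C^{0,\alpha}_{\gamma-2}$ between the usual weighted H\"older spaces on $\R^2$.

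\emph{Surjectivity.} We use the standard theory of \cite{LM}, with its H\"older version from \cite{MP}. Let $V$ be a smooth symmetric matrix function such that $|x|^2V-A$ and its $|x|\nabla$-derivatives decay like a negative power of $|x|$. If $\gamma>0$ is not one of the numbers $\operatorname{Re}\sqrt{n^2-\lambda}$, then $\Delta+V:C^{2,\alpha}_\gamma\to C^{0,\alpha}_{\gamma-2}$ is Fredholm. It is onto if and only if $(\Delta+V)w=0$ has no nonzero solution with $w=O(|x|^{-\gamma})$. By averaging, the same holds in the class of $\Gamma$-invariant functions.

For radial functions the exponents at infinity are $\pm i\sqrt\lambda$, so no such $w$ exists. Thus $T_b$ is onto in case (a).

In case (b) take first $b=a$. Then $f=af_0$ and $T_a=\Delta+f_0^{-2}A$. The components of $w$ with respect to the eigenvectors of $A$ and the Fourier modes $n\in m\mathbb Z$ solve $w''+(\lambda q-n^2)w=0$. Since $q\to1$ exponentially, a nonzero component that is $O(e^{-\gamma t})$ has $n^2\ge\lambda+1$, by \eqref{gamma}. It then belongs to $H^1(\R)$, contrary to $(N_{k,m})$. So $T_a$ is onto. The set of $b$ for which $T_b$ is not onto is locally the zero set of an analytic function, and $\Omega$ is connected. Hence $T_b$ is onto for a dense set of $b$.

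If $T_b$ is onto, it has a right inverse $Z\to C^1_\gamma$. Indeed, split $\varphi\in Z$ by a partition of unity into pieces supported in discs of radius comparable to $\jx$. Cutting off and adding their Newtonian potentials gives $v\in C^{1,1/2}_\gamma$ with $Tv-\varphi\in C^{0,\alpha}_{\gamma-2}$, and this remainder lies in the range of $T$.

\emph{Critical radii.} Consider the open set of $b$ for which $d_1''(0)>0$ and there are numbers $0<r_2^-<r_2^+<\dots<r_{k-1}^-<r_{k-1}^+$ with $\pm d_i'(r_i^\pm)>0$. Since $d_i$ is analytic, these conditions imply \eqref{crit}. It remains to show that the set is not empty, which we do by induction on $k$.

For $k=2$ we have $\Delta d_1=4/d_1>0$. Suppose that $(b_1,\dots,b_{k-1})$ works for $k-1$ sheets, with solution $\tilde f$. Since the limiting slopes are ordered and have sum zero, $\tilde f_{k-1}'(R)<0$ for all large $R$. Fix such an $R$ beyond all previous radii, and let $b_k\to-\infty$. On $[0,R]$ we have $f_j\to\tilde f_j$ in $C^2$ for $j<k$, and $f_k'\to0$. So the earlier inequalities persist, and $d_{k-1}'(R)<0$. Since $d_{k-1}'(r)\to a_{k-1}-a_k>0$ as $r\to\infty$, the induction is complete.
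\end{proof}

\begin{proof}[Proof of Proposition \ref{p2}]
Write $u=f+v$ with $\|v\|_{C^1_\gamma}\le L^{-1/2}$. In the unknowns $2L\sigma_p$, the system \eqref{match} is a $C^1$-small perturbation of $2L\sigma_p=d_i(|p|)$. It therefore has a solution as in \eqref{estu}, and $v\mapsto\sigma_p$ has Lipschitz constant $O(1/L)$.

We have $\sigma_p\Lambda_p=o(1)$ for $|x-p|\ge1/L$. For $r_*/2\le|x-p|\le1/L$ we have
\[
-\big(\tfrac13+o(1)\big)d_i(|p|)\le\sigma_p\Lambda_p\le0 .
\]
This gives $F_j-F_{j+1}\ge d_j/4$. In particular, on $B_{2R_0}\cap\operatorname{supp}\vartheta$ the values of $F$ and $f$ lie in a compact convex subset of $\Omega$ that does not depend on $\ell$.

Equation \eqref{eqF} follows from $v=T^{-1}Q(v)$, where
\[
Q(v)=\nabla U(f)+D^2U(f)v-\vartheta\nabla U(F)-\sum_p\sigma_pe_p\,\mathbf 1_{\{|x|\ge R_0\}}\Delta\Lambda_p .
\]
The functions $\Lambda_p$ are bounded in $L^4$, and $\|1-\vartheta\|_{L^4}=O(r_*^{1/2})$. Hence $\|Q(0)\|_Z\le C/L$ with $C$ independent of $\ell$. For the same reasons $\vartheta D^2U(F)-D^2U(f)$ is $o(1)$ in $L^4(B_{2R_0})$, and it is $o(1)|x|^{-2}$ outside this disc. So $Q$ has Lipschitz constant $o(1)$, and the contraction principle gives $u$ and \eqref{estu}.

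On bounded sets $|\Delta u|\le C$ and $|\nabla\Delta u|\le C/r_*$. The Newtonian representation then gives $|\nabla^2u|\le CL$. The remaining bounds follow from interior estimates and scaling.
\end{proof}

\section{Approximate equation and error}\label{s4}

For complex parametrizations we read $|Y|^2$ as the bilinear square $Y\cdot Y$. We read $\nu\,d\sigma$ as $\mathbf n\,dx$, where $\mathbf n=\partial_1X\times\partial_2X$ in oriented coordinates. We denote by $H$ the sum of the principal curvatures, with the sign fixed by $\Delta_\Sigma X=H\nu$. We shall use that a bounded map into a H\"older space is holomorphic as soon as its point values are.

\subsection{Local estimates}

\begin{lemma}\label{kernel}
Let $b(x,\varrho,\omega,t)$ be bounded and Lipschitz, and vanish for $\varrho\ge2$. The operator
\[
\varphi\mapsto\ve\int_0^1\!\!\int_{S^1}\!\int_0^\infty t\varrho^{\ve-1}\,b\,\varphi(x+t\varrho\omega)\,d\varrho\,d\omega\,dt
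\]
maps $C^\alpha$ to $C^{\alpha+\ve}$ with norm at most $C\|b\|_{C^{0,1}}$. If $b=0$ at $\varrho=0$, the norm is at most $C\ve\|b\|_{C^2}$.
\end{lemma}

\begin{proof}
For fixed $t$, the substitution $y=x+t\varrho\omega$ gives a kernel $K(x,y)$ supported in $|x-y|\le2t$, with
\[
|K|\le C\ve|x-y|^{\ve-2},\qquad|\nabla_xK|\le C\ve|x-y|^{\ve-3}.
\]
Also, $\int K(x,y)\,dy$ is uniformly Lipschitz in $x$. So for $d=|x-x'|\le1$ it suffices to bound
\[
\int|K(x,y)-K(x',y)|\,|y-x|^\alpha\,dy .
\]
The region $|y-x|\le2d$ contributes at most $Cd^{\alpha+\ve}$ by the first estimate, and so does its complement by the second. If $b=0$ at $\varrho=0$, both estimates improve by the factor $t^{-\ve}|x-y|$. Then $\int|K|\,dy\le C\ve t^{-\ve}$ and $\int|K(x,y)-K(x',y)|\,dy\le C\ve t^{-\ve}d(1+|\log d|)$.
\end{proof}

\begin{lemma}\label{self}
Let $X$ be a complex-valued map, $C^{2,\alpha}$-close to a compact family of smooth real embeddings of a closed disc. Let $\chi_0(x,z)$ be smooth, equal to $1$ near $z=0$, and supported where $|z|$ is small. On a smaller disc put
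\[
\hat S[X](x)=-\frac{2\ve}\pi\int\chi_0(x,z)\frac{(X(x+z)-X(x))\cdot\mathbf n(x+z)}{|X(x+z)-X(x)|^{3+s}}\,dz .
\]
Then $\|\hat S\|_{C^{\alpha+\ve}}\le C$ and $|\hat S-H|\le C\ve$. If $X$ is bounded in $C^{3,\alpha}$, then $\|\hat S-H\|_{C^1}\le C\ve$.
\end{lemma}

\begin{proof}
Let $z=\varrho\omega$ and $Y=\int_0^1DX(x+tz)\omega\,dt$. By Taylor's formula at $x+z$,
\begin{equation}\label{polar}
\begin{gathered}
\hat S=\ve\int_0^\infty\varrho^{\ve-1}\int_{S^1}\Psi\,d\omega\,d\varrho,\\
\Psi=\frac{2\chi_0}{\pi|Y|^{3+s}}\int_0^1t\,D^2X(x+tz)[\omega,\omega]\cdot\mathbf n(x+z)\,dt .
\end{gathered}
\end{equation}
The first bound follows from Lemma \ref{kernel}, applied to $\varphi=D^2X$. For $\varrho=0$ and $s=1$, the change of variables $\omega\mapsto DX\omega/|DX\omega|$ gives $\int_{S^1}\Psi\,d\omega=H$. This identity extends to complex $X$ by analyticity. Finally $\Psi-\Psi|_{\varrho=0,s=1}=O(\varrho^\alpha+\ve)$, and the same holds for the $x$-derivatives if $X\in C^{3,\alpha}$. Integrating in $\varrho$ gives the other two bounds.
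\end{proof}

We fix a small constant $c_1>0$. In the rest of this section, local norms refer to the metric $\rho^{-2}\mathfrak g$.

\begin{lemma}\label{other}
Let $\delta\lesssim\kappa\lesssim\delta^{1/3}$. Suppose that on a disc of radius $3c_1\rho$ the functions $G_j$ and $G_l$ have first derivatives $\lesssim\kappa$ and second derivatives $\lesssim\kappa/\rho$. Suppose also that $D=G_l-G_j$ satisfies $c\kappa\rho\le|D|\le C\kappa\rho$ and $|\operatorname{Im}D|\le|D|/10$. Let
\[
O_l(x)=-\frac{2\ve}\pi\rho^{2-\ve}\vs_l\int\chi\Big(\frac{|z|}{c_1\rho}\Big)\frac{G_l(x+z)-G_j(x)-z\cdot\nabla G_l(x+z)}{\big(|z|^2+(G_l(x+z)-G_j(x))^2\big)^{(3+s)/2}}\,dz .
\]
Then $O_l-2\ve\rho^2\vs_l/(G_j-G_l)\lesssim\ve\rho$ in $C^1$ near the center of the disc.
\end{lemma}

\begin{proof}
Both the numerator and $G_l(x+z)-G_j(x)$ differ from $D(x)$ by terms which, together with their $\rho\nabla_x$-derivatives, are $\lesssim\kappa|z|$. Also $\rho\nabla D\lesssim|D|$. So the fraction equals $D(|z|^2+D^2)^{-(3+s)/2}$ up to an error $\lesssim\kappa(|z|+|D|)^{-2-s}$, in $C^1$ with respect to $x$. The integral of this error is $\lesssim\kappa|D|^{-s}$, and so is the effect of removing the cutoff from the main term. Now
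\[
\int_{\R^2}\frac{D\,dz}{(|z|^2+D^2)^{(3+s)/2}}=\frac{2\pi}{1+s}\,\frac{(D^2)^{\ve/2}}D,
\]
and $(D^2/\rho^2)^{\ve/2}-1\lesssim\ve$. The total error is therefore $\lesssim\ve\rho^2\kappa/|D|\lesssim\ve\rho$.
\end{proof}

The main terms of the $O_l$, $l\ne j$, add up to $\ve\rho^2\vs_j\partial_jU(G)$.

\begin{lemma}\label{cone}
There is $a^\ve\in\Omega$ with $a^\ve-a\lesssim\delta$ such that the union of the cones $x_3=\delta a^\ve_j|x|$ is $s$-minimal away from the origin.
\end{lemma}

\begin{proof}
For $b$ near $a$, we evaluate \eqref{defH} for the cones $G=\delta b|x|$, with $\rho=|x|$, at a point of sheet $j$ with $|x|=1$. Points at horizontal distance at least $c_1$ contribute $O(\ve)$. By Lemmas \ref{self} and \ref{other}, the value is $\delta\vs_j\partial_j\mathcal E(b)$ up to a continuous error $\lesssim\delta^2$. Since $D^2\mathcal E(a)$ is invertible, Brouwer's theorem gives a common zero $a^\ve$ of these $k$ values with $a^\ve-a\lesssim\delta$. Scaling and rotation invariance finish the proof.
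\end{proof}

\subsection{The expansion on $\Sigma_0$}
Let $S(h)$ be the part of \eqref{defH} obtained by inserting the cutoff $\chi(\dist_{\mathfrak g}(\xi,\xi')/(c_1\rho(\xi)))$, where $y=X_h(\xi')$. Define
\[
\TT(h)=\ve\rho^2\vartheta\,\vs_j\partial_jU(G)\quad\text{on sheet }j,\qquad\RR=\HH-S-\TT,
\]
with $\TT=0$ where $\vartheta=0$. The subscript ``cone'' denotes the value of an expression for the cone of Lemma \ref{cone}. Our local model for $\HH$ is
\[
\MM(h)=\rho^2H_{\Sigma_h}+\TT(h)-\big(1-\chi(|x|/R_0)\big)(\rho^2H+\TT)_{\rm cone}.
\]

\begin{lemma}\label{expand}
For a small $c_0>0$ and complex $h$, the following hold.
\begin{itemize}
\item[(i)] If $\|h\|_{2+\alpha}<c_0\tau$, then $\|S(h)-S(0)\|_{\alpha+\ve}\lesssim\delta$ and $\|\RR(h)-\RR(0)\|_1\lesssim\delta^2$. Moreover $\rho^{-2}\HH(h)-H_{\Sigma_h}\lesssim\delta$ over $B_{R_0}$.
\item[(ii)] If also $\|h\|_{3+\alpha}<c_0\tau$, then $\|\HH(h)-\MM(h)\|_1\lesssim\delta^2$.
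\item[(iii)] $\|\MM(0)\|_1\lesssim\delta^2$.
\end{itemize}
\end{lemma}

\begin{proof}
\emph{Step 1: separation.} Where $\dist(x,P)\ge r_*/2$, the sheets are at least $c\delta\jx$ apart by Proposition \ref{p2}. For $r\le r_*$, the neck is within $O(\delta r)=o(\tau)$ of an exact catenoid, and it is at distance at least $c\delta$ from the other sheets. Hence
\begin{equation}\label{sep}
|X(\xi')-X(\xi)|\ge c\big(\tau\jx+|x-x'|\big)\qquad\text{if }\dist_{\mathfrak g}(\xi,\xi')\ge c_1\rho(\xi).
\end{equation}
Passing from $X$ to $X_h$ changes this difference by a relative amount $O(c_0)$. So the integrand of $\HH-S$ is holomorphic in $h$. We also note that the area of $\Sigma_0$ over a disc of radius $R\ge\tau$ is $O(R^2)$.

\emph{Step 2: the term $S$.} After rescaling by $\rho$, Lemma \ref{self} applies on a ball of local $C^{2,\alpha}$-radius $c\rho$ about $X$. On this ball $S=O(\rho)$ in $C^{\alpha+\ve}$. The Schwarz lemma gives $\|S(h)-S(0)\|_{\alpha+\ve}\le C\|h\|_{2+\alpha}$. Lemma \ref{self} also gives
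\begin{equation}\label{SH}
S(h)-\rho^2H_{\Sigma_h}=O(\ve\rho),
\end{equation}
pointwise in case (i) and in $C^1$ in case (ii).

\emph{Step 3: the term $\RR$.} By \eqref{sep} and the area bound,
\[
\HH-S\lesssim\ve\rho^2/\tau,\qquad\rho\nabla(\HH-S)\lesssim\ve\rho^3/\tau^2\qquad\text{over }B_{R_0}.
\]
The first bound and \eqref{SH} give the last assertion of (i). On the support of $1-\vartheta$ we have $\rho^3\le C\delta^2$, so $(1-\vartheta)(\HH-S)\lesssim\delta^2$ in $C^1$.

On the support of $\vartheta$, in sheet $j$, write $\HH-S=\sum_{l\ne j}O_l+O_{\rm far}$. Lemma \ref{other} applies with $\kappa=\delta\jx/\rho$. The term $O_{\rm far}$ only involves points with $|x-x'|\ge c\rho$, so it is $O(\ve\rho)$ in $C^1$. Thus $\RR\lesssim\delta^2+\ve\rho$ in $C^1$. This proves (i) and (ii) over any fixed bounded set.

\emph{Step 4: large $|x|$.} Here $G$ differs from the cone by $O(\delta\rho^\gamma)$. The expressions $\sum O_l-\TT$ and $S-\rho^2H$ depend only on $G$ near $x$. They are holomorphic, and $\lesssim\ve\rho$ in $C^1$, on balls of radius $c\delta\rho$ about the cone in $C^{2,\alpha}$ and in $C^{3,\alpha}$ respectively. By the Schwarz lemma they differ from their values at the cone by $\lesssim\ve\rho^\gamma$.

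In $O_{\rm far}-(O_{\rm far})_{\rm cone}$, the region $|x'|\le2R_0$ contributes $O(\ve/\rho)$. Elsewhere the two integrands, and their $\rho\nabla_x$-derivatives, differ by at most
\[
C\delta\Big(\frac{|x|^\gamma+|x'|^\gamma}{|x-x'|^{3+s}}+\frac{|x'|^{\gamma-1}}{|x-x'|^{2+s}}\Big).
\]
The integral of this over $|x-x'|\ge c_1\rho$ is $O(\delta\rho^{\gamma-1-s})$. Hence $\RR-\RR_{\rm cone}\lesssim\ve\rho^\gamma$ in $C^1$, which completes (i). Since $\HH_{\rm cone}=0$,
\[
\HH-\MM=(\RR-\RR_{\rm cone})+(S-\rho^2H)-(S-\rho^2H)_{\rm cone},
\]
and (ii) follows.

\emph{Step 5: proof of (iii).} The neck is a vertical perturbation of a catenoid by a function $\phi\lesssim\delta\rho$, in every local $C^n$ norm. For $|t|\le2$ this gives $\MM(0)\lesssim\delta\tau$. For $|t|\ge2$ the catenoid is a minimal graph with slope $O(\tau/\rho)$. The mean curvature operator of a graph is the Laplacian plus terms of cubic order, so
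\[
\rho^2(H-\vs_j\Delta\phi)\lesssim(\tau/\rho+\delta)^2\delta\rho\lesssim\delta^2 .
\]
By \eqref{eqF}, $\Delta\phi=-\delta\vartheta\,\partial_jU(F)$. Since $G-\delta F=O(\tau^3/r^2)$, the term $\rho^2\vs_j\Delta\phi$ cancels $\TT(0)$ up to $O(\tau^3)$.

On the other sheets and on the rest of any bounded set, the same computation applies. The interpolation adds an error $O(\tau^3)$. The correction in \eqref{sheets} and the cone term in $\MM$ add errors $\lesssim\delta^2$.

For large $|x|$ we have $G=\delta(a^\ve|x|+w)$, where $w=F-a|x|=O(\rho^\gamma)$ satisfies
\[
\Delta w+\nabla U(a|x|+w)-\nabla U(a|x|)=0 .
\]
Replacing $a$ by $a^\ve$ in this identity produces an error $\lesssim\delta\rho^{\gamma-2}$. The cubic terms of $H$ differ from those of the cone by $O(\delta^3\rho^{\gamma-2})$. So $\MM(0)\lesssim\delta^2\rho^\gamma$. All these bounds hold in $C^1$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p3}]
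At scale $\rho$, the map $X_h$ is a small $C^2$ perturbation of $X$. Together with \eqref{sep}, this shows that $\Sigma_h$ is properly embedded. Since the gaps are at least $c\delta\jx$ on the support of $\vartheta$, we have $\|\TT(h)-\TT(0)\|_1\lesssim\|h\|_1$. The two estimates now follow from Lemma \ref{expand}.
\end{proof}

\section{Linear theory}\label{s5}

We first invert the differential operator $\LL=\MM'(0)$. We then reduce $\HH'(0)$ to $\LL$ by means of a parametrix.

\begin{lemma}\label{classical}
There is a linear map $\varphi\mapsto(h,(c_p))$ such that
\[
\LL h=\varphi+\sum_pc_p\cdot Z_p,\qquad\|h\|_{3+\alpha}+\sum_p|c_p|\lesssim\delta^{-1/8}\|\varphi\|_{1+\alpha}.
\]
\end{lemma}

\begin{proof}
Let $\|\varphi\|_*=\|(\rho/\jx)^{-1/8}\varphi\|_\alpha$, so that $\|\varphi\|_*\lesssim\delta^{-1/8}\|\varphi\|_\alpha$. By Schauder estimates it is enough to solve the equation with $\|h\|_{2+\alpha}+\sum|c_p|\le C\|\varphi\|_*$. By a Neumann series it is enough to do so up to an error of $*$-norm $O(1/L)\|\varphi\|_*$. We assume $\|\varphi\|_*=1$.

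For a function $h$, let $\hat h_j$ be $\vs_j$ times its restriction to sheet $j$. Define
\[
\LL_0h=\rho^2J(\varpi h)+\rho^2\vartheta\,\vs_j\big(D^2U(f)\hat h\big)_j .
\]
On the necks, $J=r^{-2}(\partial_t^2+\partial_\theta^2+2\sech^2t)$ is the Jacobi operator of the catenoid and $\varpi=N\cdot\nu_c\in[\frac12,1]$. Elsewhere $J=\Delta$ and $\varpi=1$. For $|t|\ge2$ the two definitions differ by a relative amount $O(\tau^2/r^2)$, and we interpolate on $\ell\le r\le2\ell$.

The mean curvature parts of $\LL$ and $\LL_0$ have coefficients that differ by $\lesssim\delta$. By \eqref{estu}, the coefficients of the interaction terms differ by $O(\rho^2(1+|\log\rho|)/L)$ near $P$ and by $O(1/L)$ elsewhere. Hence $\|(\LL-\LL_0)h\|_*\le CL^{-1}\|h\|_{2+\alpha}$, and we may work with $\LL_0$.

\emph{Step 1: near $P$.} On the whole catenoid at $p$ we solve
\[
\rho^2Jw=\chi(4r/\ell)\varphi+c_p\cdot Z_p,\qquad|w|\le Cr^{1/8},\quad|c_p|\le C\tau^{1/8}.
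\]
In Fourier modes the equation reads $w_n''+(2\sech^2t-n^2)w_n=\psi_n$, where $\psi_n=O((\tau\cosh t)^{1/8})$.
\begin{itemize}
\item For $|n|\ge2$, the barrier $\cosh^{1/8}t$ gives a solution with $|w_n|\le Cn^{-2}r^{1/8}$.
\item For $n=0$ we solve with zero Cauchy data at $t=0$. The homogeneous solutions are $\tanh t$ and $t\tanh t-1$, so the Green kernel is $O(1+|t-t'|)$, and $|w_0|\le Cr^{1/8}$.
\item For $|n|=1$ we choose $c_p$ so that $\int\psi_n\sech t\,dt=0$. Then
\[
w_n=\sech t\int_0^t\cosh^2t'\int_{-\infty}^{t'}\psi_n\sech t''\,dt''\,dt'
\]
is a solution, and it is $O(r^{1/8})$.
\end{itemize}
On each of the other sheets over $p$ we take
\[
w(x)=\frac1{2\pi}\int\log\frac{|x-y|}{|p-y|}\;\big(\rho^{-2}\chi(4r/\ell)\varphi\big)(y)\,dy=O(r^{1/8}).
\]
Let $h_1$ be the sum of all the functions $\chi(2r/\ell)w/\varpi$. Then $\|h_1\|_{2+\alpha}\le C$. Put $\varphi_1=\varphi+\sum c_p\cdot Z_p-\LL_0h_1$. For $r\le\ell/4$, only the interaction term contributes to $\varphi_1$. So $\varphi_1$ vanishes for $r\le r_*$, and it is $O(\rho^2)$ in the local $C^\alpha$ norm near $P$. Hence $\|\rho^{-2}\hat\varphi_1\|_Z\le C$.

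\emph{Step 2: the sheets.} Let $v=T^{-1}(\rho^{-2}\hat\varphi_1)$. Near $p$, the function $v-v(p)$ is $O(\rho)$ in the local $C^{2,\alpha}$ norm, by the $C^1$ bound and Schauder estimates. We put $h_2=\vs_jv_j$ on the graphs \eqref{sheets}. On the neck at $p\in P_i$ we put
\[
\varpi h_2=\beta(t)+\zeta(t)\vs_i\big(v_i(x)-v_i(p)\big)+\zeta(-t)\vs_{i+1}\big(v_{i+1}(x)-v_{i+1}(p)\big),
\]
where
\[
\beta(t)=\beta_1\tanh t+\beta_2\frac{t\tanh t-1}{\log(2/\tau_p)},\qquad\beta_2+\beta_1=\vs_iv_i(p),\quad\beta_2-\beta_1=\vs_{i+1}v_{i+1}(p).
\]
We interpolate on $\ell\le r\le2\ell$. The function $\beta$ is bounded on the neck and $J\beta=0$. For $r\ge r_*$ we have $\beta=\beta_2\pm\beta_1+O((1+|\log r|)/L)$ on the two halves.

Thus $\|h_2\|_{2+\alpha}\le C$. The error $\LL_0h_2-\varphi_1$ is supported in the discs $r\le2\ell$, where its local $C^\alpha$ norm is at most
\[
C\tau+C\min(\rho,r_*)^2+C\rho^2(1+|\log\rho|)/L .
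\]
The first term comes from $\zeta$ and from $J-\Delta$. The second comes from $1-\vartheta$, and the third from $\beta$ and the interpolation. All three have $*$-norm $O(1/L)$. So $h_1+h_2$ is the required approximate solution.
\end{proof}

\begin{lemma}\label{parametrix}
There are linear operators $\mathcal P$ and $\mathcal K$ such that
\begin{gather*}
\|\mathcal P\varphi\|_{2+\alpha}+\|\mathcal K\varphi\|_{1+\alpha}\lesssim\|\varphi\|_{\alpha+\ve},\\
\|\HH'(0)\mathcal P\varphi-\varphi-\mathcal K\varphi\|_{\alpha+\ve}\lesssim\delta\|\varphi\|_{\alpha+\ve}.
\end{gather*}
\end{lemma}

\begin{proof}
Call an operator on $C^{2,\alpha}$ negligible if it is the sum of an operator into $C^{1,\alpha}$ of norm $\lesssim1$ and an operator into $C^{\alpha+\ve}$ of norm $\lesssim\delta$. The multiplication operator $\TT'(0)$ is negligible. So is $\RR'(0)$, by Lemma \ref{expand}(i) and Cauchy's estimate. It remains to treat $S'(0)$. This operator has bounded range of interaction in the metric $\rho^{-2}\mathfrak g$. Using a partition of unity, and averaging over $\Gamma$ at the end, we may therefore work in one rescaled chart.

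We use the coordinates $(t,\theta)$ on the necks and $x$ elsewhere. In these coordinates the rescaled $X$ is conformal up to a smooth error $\lesssim\delta$. Differentiate \eqref{polar} in the direction $hN$. The terms without $D^2h$ are bounded from $C^{2,\alpha}$ to $C^{1,\alpha}$. The remaining term is an operator as in Lemma \ref{kernel}, acting on $D^2h[\omega,\omega]$. Its coefficient $b$ is smooth, and
\[
b|_{\varrho=0}=\tfrac2\pi(N\cdot\mathbf n)|DX\omega|^{-3-s}.
\]
This is positive, and it is independent of $\omega$ up to an error $\lesssim\delta$. By the two parts of Lemma \ref{kernel}, we may replace $b$ by $\chi(\varrho)$ times a positive function of $x$, with negligible error. Undoing Taylor's formula, we are left with a positive smooth multiple of
\[
-\frac{2\ve}\pi\int\chi(|z|)\frac{h(x+z)-h(x)-z\cdot\nabla h(x+z)}{|z|^{3+s}}\,dz .
\]
Removing $\chi$ is again negligible. After an integration by parts the operator becomes
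\[
\frac{2\ve s}\pi\,\mathrm{p.v.}\!\int\frac{h(x+z)-h(x)}{|z|^{3+s}}\,dz=-(1+o(1))(-\Delta)^{1-\ve/2}h,
\]
where $1+o(1)$ is a constant. So, up to a negligible operator, $S'(0)=-\mu(-\Delta)^{1-\ve/2}$ in the chart, with $\mu\ge c$ uniformly smooth.

For $\varphi$ supported in the chart let $w=-(1+(-\Delta)^{1-\ve/2})^{-1}(\varphi/\mu)$. The kernel of this resolvent is a probability density, and its Littlewood--Paley piece at frequency $2^n$ has $L^1$ norm $O(2^{-n(2-\ve)})$. Hence $\|w\|_{C^{2,\alpha}}\le C\|\varphi\|_{C^{\alpha+\ve}}$. Let $\mathcal P\varphi=\tilde\chi w$, where $\tilde\chi$ is a cutoff equal to $1$ on the support of $\varphi$. The commutator $[(-\Delta)^{1-\ve/2},\tilde\chi]w$ equals $w(-\Delta)^{1-\ve/2}\tilde\chi$ plus a constant of size $O(\ve)$ times
\[
\int\big(\tilde\chi(x+z)-\tilde\chi(x)\big)\big(w(x+z)-w(x)\big)|z|^{\ve-4}\,dz .
\]
It is thus bounded from $C^{2,\alpha}$ to $C^{1,\alpha}$. Since $-\mu(-\Delta)^{1-\ve/2}w=\varphi+\mu w$, the lemma follows.
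\end{proof}

\begin{proof}[Proof of Proposition \ref{p4}]
Let $(h_1,(c_p))$ be given by Lemma \ref{classical} with right-hand side $-\mathcal K\varphi$. By Lemma \ref{expand}(ii) and Cauchy's estimate,
\[
\|(\HH'(0)-\LL)h_1\|_1\lesssim\delta\|h_1\|_{3+\alpha}\lesssim\delta^{7/8}\|\varphi\|_{\alpha+\ve}.
\]
So $\mathcal P\varphi+h_1$ solves the equation up to an error $\lesssim\delta^{7/8}\|\varphi\|_{\alpha+\ve}$ in $\CC^{\alpha+\ve}$. A Neumann series gives an exact solution.

For the continuity, fix $\delta$. Identify the surfaces $\Sigma_0$ for different $P$ by equivariant diffeomorphisms that preserve $x$ at infinity and depend continuously on $P$ in $C^\infty$. Then $X$, $N$, $\rho$ and $Z_p$ vary continuously. Steps 1, 2 and 4 of the proof of Lemma \ref{expand} apply also to variations of $X$ in arbitrary directions on a compact set. So $\HH$ and $\HH'(0)$ vary continuously in norm. A solution operator at one $P$ therefore perturbs to nearby $P$, with at most twice the bound. We patch these operators with a partition of unity in $P$.
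\end{proof}

\section{The forces on the necks}\label{s6}

\begin{proof}[Proof of Proposition \ref{p5}]
Let $V$ be the part of the neck of $\Sigma_h$ that lies over the disc $r\le\delta^{1/2}$ about $p\in P_i$. Let $\nu'$ be the horizontal part of its normal, and define
\[
\Phi_p=-\frac1{2\pi\delta\tau_p}\int_V\rho^{-2}(c_p\cdot Z_p)\,\nu'\,d\sigma .
\]
This is continuous in $P$ and equivariant. On $|t|\le2$ we have $\nu'=\pm\sech t\,(\cos\theta,\sin\theta)+o(1)$. So $\Phi_p$ is the image of $c_p$ under an invertible matrix.

By \eqref{proj} and Lemma \ref{expand}(i), we have $H-\rho^{-2}c_p\cdot Z_p\lesssim\delta$ on $V$. Also $\nu'\lesssim\delta/\rho$ there. Hence
\begin{equation}\label{flux}
\int_VH\nu'\,d\sigma+2\pi\delta\tau_p\Phi_p\lesssim\delta^{5/2}.
\end{equation}
Since $\Delta_\Sigma X=H\nu$, the integral in \eqref{flux} is the horizontal part of the integral of the conormal over $\partial V$. Let $n=(x-p)/r$. The boundary circle on sheet $j\in\{i,i+1\}$ contributes
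\[
\oint\Big(\sqrt{1+|\nabla G_j|^2}\,n-\frac{\partial_nG_j\,\nabla G_j}{\sqrt{1+|\nabla G_j|^2}}\Big)
=\oint\Big(\tfrac12|\nabla G_j|^2n-\partial_nG_j\,\nabla G_j+O(|\nabla G_j|^4)\Big).
\]
On this circle, \eqref{neck}, Proposition \ref{p2} and \eqref{proj} give
\[
\nabla G_j-\Big(\pm\frac{\tau_p}r\,n+\delta\nabla u^p_j(p)\Big)\lesssim\frac{\tau^3}{r^3}+\delta r+\frac{\delta^{7/4}}r\lesssim\delta^{5/4},
\]
with the upper sign for $j=i$. In the quadratic expression, only the cross term between $\pm\tau_pn/r$ and $\delta\nabla u_j^p(p)$ has nonzero integral. So the contribution is $\mp2\pi\delta\tau_p\nabla u_j^p(p)$, up to an error $\lesssim\delta^{9/4}$. Adding the two circles and using \eqref{flux}, we obtain
\[
\Phi_p-\nabla(u_i^p-u_{i+1}^p)(p)\lesssim\delta^{1/4}.\qedhere
\]
\end{proof}

\end{document}
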